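\documentclass[a4paper]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BC}{\mathbb{C}} \newcommand{\BE}{\mathbb{E}} \newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}} \newcommand{\BR}{\mathbb{R}} \newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}} \newcommand{\CB}{\mathcal{B}} \newcommand{\CO}{\mathcal{O}}
\newcommand{\CZ}{\mathcal{Z}} \newcommand{\RN}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}} \newcommand{\fb}{\mathfrak{b}} \newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}} \newcommand{\fe}{\mathfrak{e}} \newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}} \newcommand{\fm}{\mathfrak{m}} \newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}} \newcommand{\fq}{\mathfrak{q}} \newcommand{\fr}{\mathfrak{r}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\Gal}{\mathrm{Gal}} \newcommand{\Aut}{\mathrm{Aut}}
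\DeclareMathOperator{\ord}{ord}
\newcommand{\ov}{\overline}
\newcommand{\s}{\medskip\noindent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{CM Elliptic Curves over Ray Class Fields and Nonvanishing of Hecke $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction and Main Results}

Let $K$ be an imaginary quadratic field and $E$ an elliptic curve over $K$ with complex multiplication by $\CO_K$. The oldest examples are the curves $x^3+y^3=n$ over $\BQ(\sqrt{-3})$. Cai, Shu and Tian \cite{CST} studied the cube sum problem by asking which cubic characters occur in the Mordell-Weil group of one such curve over abelian extensions of $K$. For twists which are again elliptic curves over $\BQ$, much more is now known. Burungale and Tian \cite{BT} have completed the proof of Sylvester's conjecture, and the Birch and Swinnerton-Dyer conjecture in Selmer corank at most one has been announced in \cite{OA1,OA2}.

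Here we consider all the characters of a ray class field. Almost none of them should occur in the Mordell-Weil group, so almost all the twisted central $L$-values should be nonzero. Rohrlich \cite{R1,R2} and Greenberg \cite{Gre} proved results of this kind when the ramification is confined to a fixed finite set of primes. Chinta \cite{Ch} proved one for Dirichlet twists of prime conductor. Our first theorem places no condition on the conductor.

\begin{thm}\label{th:1}
Let $E/K$ be as above and let $\fm$ be any ideal of $\CO_K$ of norm $N\geq 100$. Let $F$ be either the ray class field of $K$ modulo $\fm$ or the division field $K(E[\fm])$. Then
\[\ord_{s=1}L(s,E/F)\ll_E\ [F:K]\cdot\frac{\log\log\log N}{\log\log N}.\]
Moreover, the number of characters of $\Gal(F/K)$ which occur in $E(F)\otimes_\BZ\BC$ is $O_E([F:K]/\log\log N)$.
\end{thm}

In particular, the analytic rank of $x^3+y^3=n$ over its $m$-division field $F$ is $o([F:\BQ])$ as $m$ tends to infinity through all integers.

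Theorem \ref{th:1} follows from a result on Hecke characters, valid for any class number and any even weight. Let $K$ be an imaginary quadratic field of discriminant $d$, with ring of integers $\CO$, class number $h$ and $w$ units. Fix an integer $k\geq 1$. For a nonzero ideal $\fm$ of $\CO$, denote by $X(\fm)$ the set of Hecke characters $\varphi$ of conductor exactly $\fm$ such that
\[\varphi(\alpha\CO)=\alpha^{2k-1}\qquad\text{for all }\alpha\equiv 1 \bmod^\times\fm.\]
The series $\sum_\fa\varphi(\fa)q^{\RN\fa}$ is a newform of weight $2k$ and level $|d|\RN\fm$ (\cite{Miyake}, Theorem 4.8.2). Every newform of even weight with complex multiplication arises in this way. The center of the functional equation of $L(s,\varphi)$ is $s=k$.

\begin{thm}\label{th:2}
For every ideal $\fm$ of norm $N\geq 100$ we have
\begin{enumerate}
\item $\displaystyle\#\{\varphi\in X(\fm): L(k,\varphi)=0\}\ll\frac{\#X(\fm)}{\log\log N}$;
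\item $\displaystyle\sum_{\varphi\in X(\fm)}\ord_{s=k}L(s,\varphi)\ll\#X(\fm)\cdot\frac{\log\log\log N}{\log\log N}$.
\end{enumerate}
The implied constants depend only on $K$ and $k$.
\end{thm}

Kato proved that the central Bloch-Kato Selmer groups of a newform are finite when its central value is nonzero (\cite{Kato}, Theorem 14.2). They are therefore finite for a proportion $1-o(1)$ of the characters in $X(\fm)$.

These results have two limitations. First, we do not bound the multiplicity in $E(F)\otimes\BC$ of the exceptional characters. So the estimate in Theorem \ref{th:1} is proved for the analytic rank and not for the Mordell-Weil rank. Second, the self-dual characters, among them those attached to rational cube sums, have density zero in $X(\fm)$. Our theorems say nothing about that subfamily, and they settle no new case of the cube sum problem over $\BQ$.

We now describe the proof. By a theorem of Shimura \cite{Sh}, the set of $\varphi$ with $L(k,\varphi)=0$ is stable under $\Aut(\BC/K)$. The method of Rohrlich and Chinta is to average the central value over one Galois orbit, which requires the orbit to be large in terms of the conductor. For composite $\fm$ every orbit may be small, because the exponent of $(\CO/\fm)^\times$ can be much smaller than its order. On the other hand, mollified moments over all of $X(\fm)$ give only a positive proportion of nonvanishing.

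We show instead that the mollified central values at different conjugates of $\varphi$ are uncorrelated as $\varphi$ runs over $X(\fm)$. Their average over a set of conjugates, even one whose size is a power of $\log N$, is then close to $1$ for almost all $\varphi$. This average is $0$ when $L(k,\varphi)=0$.

Conjugation acts on the finite part of $\varphi$ by a power map. The correlations are thus controlled by the congruence $\alpha^a\equiv g\beta^b\bmod\fm$ and by the exponential sums attached to binomials $rt^a+st^b$. If $\fm$ has a large prime factor, we take $a$ and $b$ small and use the two largest primes dividing $\fm$. This handles all terms of the approximate functional equation except those in finitely many narrow ranges, and the mollifier makes these small in mean square. If $\fm$ has no large prime factor, we take $a$ and $b$ at random. A weak saving at most primes is then enough, because $\fm$ has divisors of almost every size.

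Several ingredients have precedents. Chinta \cite{Ch} combined Galois averages with a mollifier. Fouvry, Kowalski and Michel \cite{FKM} studied averages of $L(\frac12,\chi^a)L(\frac12,\chi^b)$ over Dirichlet characters of prime modulus, for fixed $a$ and $b$. Binomial sums were bounded on average over the exponent by Canetti et al.\ \cite{CFK}. Our mollifier has smoothed Barban-Vehov weights (see Graham \cite{Gra}), which we estimate by the Fourier method of Green and Tao \cite{GT}. The treatment of zeros of high order is in the spirit of \cite{KMV} and \cite{HM}. We do not use \cite{BT}, \cite{OA1} or \cite{OA2}.

\section{Power Maps on Ray Class Groups}

From now on, implied constants depend only on $K$ and $k$, and $N=\RN\fm$ is sufficiently large. Put
\[\Delta=\exp(\log N/\log\log N).\]
Any fixed divisor function is $\ll\Delta^{O(1)}$ on ideals of norm at most $N$, and so is any fixed power of $\log N$. For an ideal $\fq$ write $G_\fq=(\CO/\fq)^\times$. Let $C$ be the ray class group modulo $\fm$, and $[\fa]\in C$ the class of an ideal $\fa$ prime to $\fm$.

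\s{\bf Local Theory.}
Let $a,b$ be positive integers prime to $\#G_\fq$. For characters $e_1,e_2$ of the additive group $\CO/\fq$, put
\[S(e_1,e_2)=\sum_{t\in G_\fq}e_1(t^a)e_2(t^b).\]
Let $\fg(e_1,e_2)$ be the greatest divisor $\fg$ of $\fq$ such that $e_1$ and $e_2$ are trivial on $\fq\fg^{-1}$. Define
\[\beta_{a,b}(\fq)=\max_{e_1,e_2}\frac{|S(e_1,e_2)|}{\RN\fq\cdot\RN\fg(e_1,e_2)}.\]
Then $\beta_{a,b}(\fq)\leq1$, and it depends on $(a,b)$ only through $a/b$ modulo $\#G_\fq$. By the Chinese remainder theorem it is multiplicative in $\fq$.

Let $\fq=\fp^\nu$ be a prime power, $q=\RN\fp$, and $p$ the residue characteristic. Fix a primitive additive character $e$ of $\CO/\fq$. We may write $e_1(x)=e(rx)$ and $e_2(x)=e(sx)$. Then $\fg=(r,s,\fq)$, and we denote the sum by $S(r,s)$. Since $\CO_\fp^\times$ is the product of a finite cyclic group and at most two copies of $\BZ_p$, each group $G_{\fp^f}$ is generated by three elements.

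\begin{lem}\label{le:local}
\begin{enumerate}
\item If $\nu\geq2$ and $f=\lfloor\nu/2\rfloor$, then $\beta_{a,b}(\fp^\nu)\leq q^{-f}\,\#G_{\fp^f}[a-b]$.
\item If $a\neq b$ and $a,b\leq H$, then $\beta_{a,b}(\fp)\leq Hq^{-1/2}$, and $\beta_{a,b}(\fp^\nu)\leq H^3q^{-1}$ for $\nu\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Here $p$ divides $\#G_\fq$, so $p\nmid ab$. Replace $t$ by $t(1+z)$ and average over $z\in\fp^{\nu-f}/\fp^\nu$. As $z^2\in\fp^\nu$, the only terms which survive are those with
\[art^a+bst^b\equiv0\bmod\fp^f.\]
Write $\fg=\fp^j$. If $j\geq f$, the trivial bound gives $|S(r,s)|\leq q^{\nu+j-f}$. If $j<f$, the congruence is either insoluble or prescribes $t^{a-b}$ modulo $\fp^{f-j}$. It then has at most $q^{\nu+j-f}\,\#G_{\fp^{f-j}}[a-b]$ solutions. Finally, a quotient of a finite abelian group has no more $(a-b)$-torsion than the group itself.

(2) If $H<p$ and $(r,s)\neq(0,0)$ in $\CO/\fp$, then $rt^a+st^b$ is a nonconstant polynomial of degree prime to $p$. Weil's bound (\cite{LN}, Theorem 5.38) gives $|S(r,s)|\leq(H-1)\sqrt q+1$. If $H\geq p$, then $Hq^{-1/2}\geq1$ and there is nothing to prove. The case $\nu\geq2$ follows from (1).
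\end{proof}

\begin{lem}\label{le:average}
The mean of $\beta_{a,1}(\fp^\nu)$ over the units $a$ modulo $\#G_{\fp^\nu}$ is $\ll q^{-\nu/30}$.
\end{lem}

\begin{proof}
Suppose first that $\nu\geq2$, and put $G=G_{\fp^f}$ with $f=\lfloor\nu/2\rfloor\geq\nu/3$. An element of order $j$ is killed by $a-1$ with probability $1/\#(\BZ/j)^\times\ll j^{-1/2}$. At most $J^4$ elements of $G$ have order at most $J$. Take $J=(\#G)^{1/5}$. By Lemma \ref{le:local} (1), the mean is $\ll J^4/\#G+J^{-1/2}\ll q^{-f/10}$.

Now let $\nu=1$. Let $\CZ$ be the set of $x\in(\BF_q^\times)^4$ with $x_1+x_2=x_3+x_4$. Let $I(a,b)$ be the number of $x\in(\BF_q^\times)^4$ such that $x^a$ and $x^b$ lie in $\CZ$, where powers are taken coordinatewise. By orthogonality,
\[\sum_{r,s}|S(r,s)|^2=q^2(q-1),\qquad\sum_{r,s}|S(r,s)|^4=q^2I(a,b).\]
If $(r,s)\neq(0,0)$, the $q-1$ pairs $(rt^a,st^b)$ are distinct and give the same sum. Hence $\beta_{a,1}(\fp)^4\ll I(a,1)/q^3$.

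Let $\mathcal J$ be the set of positive integers up to $q^{1/3}$ which are prime to $q-1$. By inclusion-exclusion, $\#\mathcal J\gg q^{1/4}$. For distinct $i,j\in\mathcal J$, Lemma \ref{le:local} (2) and the two identities above give $I(i,j)\leq q^2+q^{8/3}$. Averaging over all the maps $x\mapsto x^a$ is an orthogonal projection $\Pi$ on the space of functions on $(\BF_q^\times)^4$, with counting measure. The mean of $I(a,1)$ is $\|\Pi\mathbf1_\CZ\|^2$. The function
\[x\longmapsto\frac1{\#\mathcal J}\sum_{j\in\mathcal J}\mathbf1_\CZ(x^j)\]
has the same projection as $\mathbf1_\CZ$, and the square of its norm is $\ll q^3/\#\mathcal J+q^{8/3}\ll q^{11/4}$. So the mean of $\beta_{a,1}(\fp)^4$ is $\ll q^{-1/4}$. By H\"older's inequality, the mean of $\beta_{a,1}(\fp)$ is $\ll q^{-1/16}$.
\end{proof}

\s{\bf Global Theory.}
Put $n=|d|\,h\,\#G_\fm$, which is a multiple of $\#C$, and let
\[\CA=\{a\in(\BZ/n)^\times: a\equiv1\bmod|d|\}.\]
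For $a,b\in\CA$ and $Y\geq1$, define
\[T_{a,b}(Y)=\max_{g\in C}\#\big\{(\fa,\fb):\ \RN\fa\leq Y,\ \RN\fb\leq Y,\ [\fa]^a=g[\fb]^b\big\},\]
where $\fa$ and $\fb$ are integral ideals prime to $\fm$. We need to improve on the bound $O(Y)$ by a power of $N$.

\begin{lem}\label{le:count}
\begin{enumerate}
\item For every divisor $\fq$ of $\fm$,
\[T_{a,b}(Y)\ll\Delta^{O(1)}\left(\frac{Y^2}{\RN\fq}+\beta_{a,b}(\fq)\RN\fq\right).\]
\item If $1\leq r\leq10^8$ is an integer and $Y^r\leq N$, then $T_{a,b}(Y)^r\ll\Delta^{O(1)}T_{a,b}(Y^r)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The ideal $\fm$ has $O(\log N)$ prime factors. So each ideal class contains a prime not dividing $\fm$ of norm at most $(\log N)^2$. Fix the ideal classes of $\fa$ and $\fb$, and multiply by such primes to make both principal. Then $\alpha^a\equiv g'\beta^b\bmod\fm$ for the generators, where $g'$ is one of at most $w$ elements of $G_\fm$. We keep this congruence only modulo $\fq$. Its solutions in $G_\fq^2$ are the pairs $(g_1t^b,t^a)$ with $t\in G_\fq$, where $g_1^a=g'$. We must count their lifts $(\alpha,\beta)$ with norms at most $Y'=Y(\log N)^2$.

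Choose a nonnegative Schwartz function $\Psi$ on $\BC$, at least $1$ on the unit disc, whose Fourier transform has compact support. Let $\fD$ be the different of $K$. By Poisson summation,
\[\sum_{\alpha\equiv x\bmod\fq}\Psi\left(\frac\alpha{\sqrt{Y'}}\right)=\frac1U\sum_{y\in(\fq\fD)^{-1}}c_y\,e^{2\pi i\,\mathrm{Tr}(xy)},\qquad U=\frac{\RN\fq}{Y'}.\]
Here $c_y\ll1$, and $c_y=0$ unless $\RN(y\fq\fD)\ll U$. Apply this to $\alpha$ and $\beta$, and sum over $t$. The pair of frequencies $(0,0)$ contributes $O(\RN\fq/U^2)$. Any other pair $(y,y')$ contributes $O(U^{-2}\beta_{a,b}(\fq)\RN\fq\,\RN\fg)$, where $\fg=(y\fq\fD,y'\fq\fD,\fq)$. A given divisor $\fg$ of $\fq$ can occur only if $\RN\fg\ll U$, and it then occurs for $O((U/\RN\fg)^2)$ pairs. Summing over $\fg$ proves (1).

(2) The product of $r$ solutions for $g$ is a solution for $g^r$, with norms at most $Y^r$. By the divisor bound, each product arises $\ll\Delta^{O(1)}$ times.
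\end{proof}

\begin{prop}\label{pro:choice}
Let $0<\kappa\leq10^{-8}$. There exist $\eta\in\{10^{-3},10^{-8}\}$, a nonempty set $\CB\subset\CA$, and a union $\Omega\subset[10\eta,\infty)$ of $O(1)$ intervals of length $4\kappa$ with the following property. For all pairs $(a,b)\in\CB^2$ outside a proportion $O((\log N)^{-1/100})$,
\begin{equation}\label{eq:good1}
\beta_{a,b}(\fm)\leq N^{-6\eta},
\end{equation}
and
\begin{equation}\label{eq:good2}
T_{a,b}(N^y)\ll\Delta^{O(1)}N^{y-\eta\kappa}\qquad\text{for all }y\in[\eta,1-\eta/2]\setminus\Omega.
\end{equation}
The implied constants do not depend on $\kappa$.
\end{prop}

\begin{proof}
Put $\varepsilon=10^{-6}$.

Assume first that every prime factor of $\fm$ has norm at most $N^\varepsilon$. Take $\eta=10^{-3}$, $\CB=\CA$ and $\Omega=\emptyset$. For each integer $j$ with $\eta\leq j\varepsilon\leq1$, choose a divisor $\fq_j$ of $\fm$ with
\[N^{j\varepsilon}\leq\RN\fq_j\leq N^{(j+1)\varepsilon}.\]
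The last of these is $\fm$ itself. Fix $j$, and call a prime power $\fp^\nu\,\|\,\fq_j$ of norm $x$ \emph{bad} for $(a,b)$ if $\beta_{a,b}(\fp^\nu)>x^{-1/60}$. The ratio $a/b$ is uniformly distributed in $\CA$, which has bounded index in $(\BZ/n)^\times$. So by Lemma \ref{le:average}, $\fp^\nu$ is bad with probability $O(x^{-1/60})$. There are $O(\log N)$ such prime powers, and each value of $x$ occurs at most twice. The expected sum of $\log x$ over the bad ones is therefore
\[\ll\sum x^{-1/60}\log x\ll\sum x^{-1/100}\ll(\log N)^{99/100}.\]
By Markov's inequality, this sum is at most $\frac12\log\RN\fq_j$ except with probability $O((\log N)^{-1/100})$. Since there are only $O(1)$ values of $j$, we may assume that
\[\beta_{a,b}(\fq_j)\leq(\RN\fq_j)^{-1/120}\qquad\text{for all }j.\]
This implies \eqref{eq:good1}. Given $y\in[\eta,1-\eta/2]$, choose $j$ with $y+\varepsilon\leq j\varepsilon<y+2\varepsilon$. Then
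\[\frac{N^{2y}}{\RN\fq_j}\leq N^{y-\varepsilon},\qquad\beta_{a,b}(\fq_j)\RN\fq_j\leq N^{y+3\varepsilon-\eta/120}\leq N^{y-\varepsilon}.\]
So \eqref{eq:good2} follows from Lemma \ref{le:count} (1).

Assume next that $\fm$ has a prime factor of norm greater than $N^\varepsilon$. Take $\eta=10^{-8}$. Let $\CB$ be the set of primes $a\leq H=(\log N)^2$ with $a\equiv1\bmod|d|$ and $a\nmid n$. Since $n$ has $O(\log N)$ prime factors, $\#\CB\geq\log N$. It is therefore enough to treat the pairs with $a\neq b$.

Write $\fm=\fp_1\cdots\fp_m$, with repetitions allowed, where $\RN\fp_j=N^{\ell_j}$ and $\ell_1\geq\ell_2\geq\cdots$. Put $\fq_j=\fp_1\cdots\fp_j$ and $x_j=\ell_1+\cdots+\ell_j$. Put $s_1=\ell_1/2$, and $s_j=(\ell_1+\ell_2)/2$ for $j\geq2$. We apply Lemma \ref{le:local} (2) at $\fp_1$ and $\fp_2$, which may coincide, and the trivial bound at all other primes. This gives
\[\beta_{a,b}(\fq_j)\leq H^6N^{-s_j}.\]
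As $s_j\geq\varepsilon/2=50\eta$, we obtain \eqref{eq:good1}. By Lemma \ref{le:count} (1), we also obtain
\begin{equation}\label{eq:interval}
T_{a,b}(N^y)\ll\Delta^{O(1)}N^{y-\kappa}\qquad\text{if }x_j-s_j+\kappa\leq y\leq x_j-\kappa.
\end{equation}
Since $s_j\geq\ell_j$ for $j\geq2$, the union of the intervals $[x_j-s_j,x_j]$ is $[\ell_1/2,1]$. In a minimal subcover no point lies in three intervals, so such a subcover has at most $4/\varepsilon$ members. Let $\Omega$ be the set of points within $2\kappa$ of an endpoint of a member. Then $\Omega\subset[10\eta,\infty)$, and \eqref{eq:interval} proves \eqref{eq:good2} for $y\geq\ell_1/2$.

The remaining $y$ satisfy $\eta\leq y\leq\ell_1/2-2\kappa$. Let $r$ be the least integer with $ry\geq\ell_1/2+\kappa$. Then $ry\leq\ell_1-\kappa$, and so $r\leq1/\eta$. By Lemma \ref{le:count} (2) and the case $j=1$ of \eqref{eq:interval},
\[T_{a,b}(N^y)\ll\Delta^{O(1)}N^{y-\kappa/r}\leq\Delta^{O(1)}N^{y-\eta\kappa}.\qedhere\]
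\end{proof}

\section{Nonvanishing of Central Values}

\s{\bf The Family and Its Conjugates.}
We may assume that $X=X(\fm)$ is nonempty. Write $\BE$ for the average over $\varphi\in X$, and $\|\Phi\|^2=\BE|\Phi|^2$ for a function $\Phi$ on $X$. For $\varphi\in X$ put
\[\varphi_u(\fa)=\varphi(\fa)\RN\fa^{1/2-k},\qquad\xi_\varphi(\alpha)=\varphi(\alpha\CO)\alpha^{1-2k}.\]
Thus $\varphi_u$ is unitary and $\xi_\varphi$ is a primitive character of $G_\fm$. We set $\varphi_u(\fa)=0$ on integral ideals not prime to $\fm$. For a fractional ideal $\fr$ prime to $\fm$, the number $|\BE\,\varphi_u(\fr)|$ depends only on $[\fr]\in C$. We denote it by $\omega([\fr])$.

\begin{lem}\label{le:orth}
We have
\begin{equation}\label{eq:orth1}
\sum_{g\in C}\omega(g)\ll\Delta^{O(1)},
\end{equation}
and, summing over integral ideals prime to $\fm$,
\begin{equation}\label{eq:orth2}
\sum_{\substack{\RN\fa,\RN\fb\leq Y\\ \fa\neq\fb}}\frac{\omega([\fb\fa^{-1}])}{\sqrt{\RN\fa\fb}}\ll\Delta^{O(1)}\frac YN.
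\end{equation}
\end{lem}

\begin{proof}
The set $X$ is stable under twisting by characters of the class group, so $\omega$ vanishes on nonprincipal ideals. Each primitive character $\xi$ of $G_\fm$ with $\xi(u)=u^{1-2k}$ on $\CO^\times$ equals $\xi_\varphi$ for exactly $h$ elements $\varphi$. Hence, for $\gamma\in K^\times$ prime to $\fm$,
\[\sum_{\varphi\in X}\xi_\varphi(\gamma)=\frac hw\sum_{u\in\CO^\times}u^{2k-1}\sum_{\substack{\fe\mid\fm\\ u\gamma\equiv1\bmod\fe}}\mu(\fm\fe^{-1})\,\#G_\fe.\]
Taking $\gamma=1$ shows that $\#X$ is $h/w$ times the number of primitive characters of $G_\fm$, up to $O(1)$. That number is multiplicative and nonzero, and its factor at $\fp^\nu$ is at least $\RN\fp^\nu/4$. So $\#X\gg N\Delta^{-O(1)}$, and
\[\omega([\gamma\CO])\ll\frac{\Delta^{O(1)}}N\sum_{u\in\CO^\times}\ \sum_{\substack{\fe\mid\fm\\ u\gamma\equiv1\bmod\fe}}\RN\fe.\]
At most $N/\RN\fe$ elements of $G_\fm$ are congruent to $1$ modulo $\fe$. This proves \eqref{eq:orth1}.

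For \eqref{eq:orth2}, we may assume by symmetry that $\RN\fb\geq\RN\fa$. Fix $\fe$, and suppose that $\fb=\gamma\fa$ with $\gamma\equiv1\bmod\fe$ and $\gamma\neq1$. Then $\fb'=(\gamma-1)\fa$ is a nonzero integral ideal divisible by $\fe$, and $\RN\fb'\leq4\RN\fb$. The pair $(\fa,\fb')$ determines $\gamma$ up to $w$ choices. So the sum of $(\RN\fa\fb)^{-1/2}$ over these pairs is $O(Y/\RN\fe)$, and \eqref{eq:orth2} follows.
\end{proof}

Taking $\fe=\fm$ in the last paragraph shows also that a class in $C$ contains at most one integral ideal of norm less than $N/4$. By \eqref{eq:orth2}, coefficients $c(\fa)\ll\Delta^{O(1)}$ satisfy
\begin{equation}\label{eq:mean}
\Big\|\sum_{\RN\fa\leq Y}\frac{c(\fa)\varphi_u(\fa)}{\sqrt{\RN\fa}}\Big\|^2\leq\sum_{\RN\fa\leq Y}\frac{|c(\fa)|^2}{\RN\fa}+O\left(\Delta^{O(1)}\frac YN\right).
\end{equation}

For each $a\in\CA$, choose an automorphism $\sigma_a$ of $\BC$ which raises the $n$-th roots of unity to the power $a$. It fixes $K$, because $a\equiv1\bmod|d|$. Hence $\varphi\mapsto\varphi^{(a)}=\sigma_a\circ\varphi$ is a permutation of $X$, and $\xi_{\varphi^{(a)}}=\xi_\varphi^a$. By \cite{Sh}, Theorem 1, the central value of a newform of even weight vanishes if and only if that of any conjugate newform does. So this permutation preserves
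\[X_0=\{\varphi\in X:L(k,\varphi)=0\}.\]
Fix $\varphi_0\in X$ and write $\varphi=\varphi_0\chi$, with $\chi$ a character of $C$. Then $\varphi^{(a)}=\varphi_0^{(a)}\chi^a$. For $\fa$, $\fb$ and $\gamma$ prime to $\fm$, it follows that
\begin{equation}\label{eq:conj}
\Big|\BE\,\xi_\varphi(\gamma)\,\varphi^{(a)}_u(\fa)\,\ov{\varphi^{(b)}_u(\fb)}\Big|=\omega\big([\gamma\CO][\fa]^a[\fb]^{-b}\big).
\end{equation}

Put $Q=\sqrt{|d|N}/2\pi$ and $\Lambda(z,\varphi)=Q^z\Gamma(k+z)L(k+z,\varphi)/\Gamma(k)$. Hecke's functional equation is $\Lambda(z,\varphi)=W(\varphi)\Lambda(-z,\ov\varphi)$, where
\begin{equation}\label{eq:root}
W(\varphi)=\frac{c_0\,\varphi_u(\fr_0)}{\sqrt N}\sum_{x\in G_\fm}\xi_\varphi(x)e(x),\qquad|W(\varphi)|=|c_0|=1.
\end{equation}
Here $\fr_0$ is a fractional ideal prime to $\fm$ and $e$ is a primitive additive character of $\CO/\fm$. The data $c_0$, $\fr_0$, $e$ are the same for all $\varphi\in X$ (see \cite{Miyake}, \S3.3, or \cite{IK}, \S3.8).

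For an integer $r\geq0$ and $t>0$, put
\[V_r(t)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(k+z)}{\Gamma(k)}\,t^{-z}\frac{dz}{z^{r+1}}.\]
In particular $V(t):=V_0(t)=e^{-t}\sum_{j<k}t^j/j!$, which decreases from $1$ to $0$. Shifting the contour and using the functional equation, we get for every $x>0$
\begin{equation}\label{eq:afe}
\mathop{\mathrm{Res}}_{z=0}\frac{\Lambda(z,\varphi)(x/Q)^z}{z^{r+1}}=\sum_\fb\frac{\varphi_u(\fb)}{\sqrt{\RN\fb}}V_r\left(\frac{\RN\fb}x\right)+(-1)^rW(\varphi)\sum_\fb\frac{\ov{\varphi_u(\fb)}}{\sqrt{\RN\fb}}V_r\left(\frac{x\RN\fb}{Q^2}\right).
\end{equation}
The left side is zero when $\ord_{s=k}L(s,\varphi)>r$.

\s{\bf The Mollifier.}
Let $\kappa=C_0/\log\log N$, where $C_0$ is a large constant to be chosen below. Let $\eta$, $\CB$, $\Omega$ be given by Proposition \ref{pro:choice}, and put
\[R=N^\eta,\qquad A=N^{1-\eta}.\]

\begin{lem}\label{le:sieve}
Let $f$ be a smooth real function on $[0,\infty)$ which vanishes on $[2,\infty)$. Put $\lambda_\fd=\mu(\fd)f(\log\RN\fd/\log R)$ and $\theta(\fa)=\sum_{\fd\mid\fa}\lambda_\fd$. Then
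\[\sum_\fa\frac{\theta(\fa)^2}{\RN\fa^{1+2/\log R}}\ll_f1,\qquad\text{and}\qquad\sum_{\RN\fa\leq x}\theta(\fa)^2\ll_f\frac x{\log R}\quad\text{for }x\geq R^{10}.\]
\end{lem}

\begin{proof}
Put $\mathfrak S(s)=\sum_{\fd,\fd'}\lambda_\fd\lambda_{\fd'}\RN(\fd\cap\fd')^{-s}$. The first sum is $\zeta_K(s)\mathfrak S(s)$ at $s=1+2/\log R$. The second is $c_Kx\,\mathfrak S(1)+O_f(R^4\sqrt x)$, where $c_K$ is the residue of $\zeta_K$. It suffices to show that $\mathfrak S(s)\ll_f1/\log R$ for $1\leq s\leq1+2/\log R$.

Extend $e^tf(t)$ to a smooth function of compact support on $\BR$. By Fourier inversion, there is a Schwartz function $g$ with $f(t)=\int g(u)e^{-(1+iu)t}du$ for $t\geq0$. Put $z=(1+iu)/\log R$ and $z'=(1+iu')/\log R$. Then
\[\mathfrak S(s)=\iint g(u)g(u')\prod_\fp\big(1-\RN\fp^{-s-z}-\RN\fp^{-s-z'}+\RN\fp^{-s-z-z'}\big)\,du\,du'.\]
The product is $\ll|\zeta_K(s+z+z')\,\zeta_K(s+z)^{-1}\zeta_K(s+z')^{-1}|$. The first factor is $O(\log R)$. We also have $\zeta_K(s+z)^{-1}\ll(1+u^2)/\log R$. This follows from the pole of $\zeta_K$ when $|u|$ is at most a small multiple of $\log R$, and from the trivial bound $O(\log R)$ otherwise. The lemma follows.
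\end{proof}

Fix such an $f$ which equals $1$ on $[0,1]$, and keep the notation $\lambda$, $\theta$ for it. Then $\theta(\CO)=1$, and $\theta(\fa)=0$ for $1<\RN\fa\leq R$. For $B\geq A$, define
\[D_B(\varphi)=\sum_{\fd,\fb}\frac{\lambda_\fd\,\varphi_u(\fd)\ov{\varphi_u(\fb)}}{\sqrt{\RN\fd\fb}}\,V\left(\frac{B\,\RN\fb}{Q^2\RN\fd}\right).\]
Here $\RN\fd\leq N^{2\eta}$, so the argument of $V$ is $\gg(B/A)N^{-3\eta}\RN\fb$. The sum of the absolute values of the coefficients of $D_A$ is
\begin{equation}\label{eq:l1}
\ll\sum_{\RN\fd\leq R^2}(Q^2/A)^{1/2}\ll N^{5\eta/2}.
\end{equation}

\begin{lem}\label{le:dual}
Uniformly for $B\geq A$, we have $\|D_B\|\ll\log\log N$.
\end{lem}

\begin{proof}
Let $Z$ be a random completely multiplicative function on ideals. We take the $Z(\fp)$ independent and uniform on the unit circle for $\fp\nmid\fm$, and $Z(\fp)=0$ for $\fp\mid\fm$. Let $D_B(Z)$ be obtained by putting $Z$ in place of $\varphi_u$. In both sums the terms with $\RN\fb>N^{4\eta}$ are negligible. Expand $|D_B|^2$ as a sum over $\fd,\fb,\fd',\fb'$. The terms with $\fd\fb'=\fd'\fb$ give the mean square of $D_B(Z)$. By \eqref{eq:orth2} with $Y=N^{6\eta}$, the other terms contribute $o(1)$. So it is enough to bound $D_B(Z)$ in $L^2$.

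Put $c=1/\log R$. By Mellin inversion,
\[D_B(Z)=\frac1{2\pi i}\int_{(c)}\frac{\Gamma(k+z)}{\Gamma(k)}\left(\frac{Q^2}B\right)^z\Big(\sum_\fd\frac{\lambda_\fd Z(\fd)}{\RN\fd^{1/2-z}}\Big)\Big(\sum_\fb\frac{\ov{Z(\fb)}}{\RN\fb^{1/2+z}}\Big)\frac{dz}z.\]
This identity holds in $L^2$, because the sum over $\fd$ is finite and the series over $\fb$ converges in $L^2$ uniformly on the line. Replacing that series by its complex conjugate does not change the absolute value of the integrand. For $z=c+it$, the product of the two sums then becomes
\[\sum_\fa\frac{Z(\fa)}{\RN\fa^{1/2+c-it}}\sum_{\fd\mid\fa}\lambda_\fd\RN\fd^{2c}.\]
Its $L^2$-norm is $O(1)$, by Lemma \ref{le:sieve} applied to the function $x\mapsto e^{2x}f(x)$. Finally, $(Q^2/B)^c\ll1$, and the integral of $|\Gamma(k+z)/z|$ over the line is $O(\log\log N)$.
\end{proof}

\s{\bf Proof of Theorem \ref{th:2}.}
Let $\delta_r$ be the proportion of $\varphi\in X$ with $\ord_{s=k}L(s,\varphi)>r$.

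\begin{proof}[Proof of (1)]
Take $r=0$ and $x=A/\RN\fd$ in \eqref{eq:afe}. Multiply by $\lambda_\fd\varphi_u(\fd)/\sqrt{\RN\fd}$ and sum over $\fd$. For $\varphi\in X_0$ this gives
\begin{equation}\label{eq:zero}
V(1/A)+P_0(\varphi)+P_1(\varphi)+W(\varphi)D_A(\varphi)=O(1/N),
\end{equation}
where
\[P_0(\varphi)+P_1(\varphi)=\sum_{R<\RN\fa\leq N^{1-\eta/2}}\frac{\theta(\fa)\varphi_u(\fa)}{\sqrt{\RN\fa}}V\left(\frac{\RN\fa}A\right).\]
Here $P_1$ consists of the terms with $\log\RN\fa/\log N\in\Omega$, and $P_0$ of the others. By \eqref{eq:mean}, Lemma \ref{le:sieve} and partial summation,
\begin{equation}\label{eq:norms}
\|P_0\|^2\ll1,\qquad\|P_1\|^2\ll\kappa.
\end{equation}

For a function $\Phi$ on $X$, put $\langle\Phi\rangle_{a,b}=\BE\,\Phi(\varphi^{(a)})\ov{\Phi(\varphi^{(b)})}$. Each map $\varphi\mapsto\varphi^{(a)}$ permutes $X_0$. So $\BE\,\mathbf1_{X_0}\Phi$ does not change when $\Phi(\varphi)$ is replaced by the average of $\Phi(\varphi^{(a)})$ over $a\in\CB$. By the Cauchy-Schwarz inequality,
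\begin{equation}\label{eq:cs}
|\BE\,\mathbf1_{X_0}\Phi|^2\leq\frac{\delta_0}{(\#\CB)^2}\sum_{a,b\in\CB}\langle\Phi\rangle_{a,b}.
\end{equation}
We apply this to $\Phi=P_0$ and to $\Phi=WD_A$. For the pairs excluded in Proposition \ref{pro:choice}, we use the bound $|\langle\Phi\rangle_{a,b}|\leq\|\Phi\|^2\ll(\log\log N)^2$. Now let $(a,b)$ satisfy \eqref{eq:good1} and \eqref{eq:good2}.

Divide $P_0$ into $O(\log N)$ dyadic pieces. Consider two nonempty pieces, and let $Y_1\geq Y_2$ be the largest norms occurring in them. Then $\log Y_1/\log N\notin\Omega$. For $g\in C$, the number of pairs of ideals from these pieces with $[\fa]^a[\fb]^{-b}=g$ is at most $T_{a,b}(Y_1)$. It is also $O(Y_2)$, because either ideal determines the ray class of the other, and hence the other itself. So it is $O(\sqrt{Y_2T_{a,b}(Y_1)})$. By \eqref{eq:conj} and \eqref{eq:orth1}, the two pieces contribute $\ll\Delta^{O(1)}\sqrt{T_{a,b}(Y_1)/Y_1}$. Thus
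\[\langle P_0\rangle_{a,b}\ll\Delta^{O(1)}N^{-\eta\kappa/2}\ll\Delta^{-1},\]
provided that $C_0$ is large enough, since $N^\kappa=\Delta^{C_0}$.

Next consider the root numbers. The product of the two Gauss sums coming from \eqref{eq:root} is
\[\sum_{x,y\in G_\fm}\xi_\varphi(x^ay^{-b})e(x-y)=\sum_{g\in G_\fm}\xi_\varphi(g)S_g,\qquad S_g=\sum_{t\in G_\fm}e(g_1t^b-t^a),\]
where $g_1^a=g$. The sum $S_g$ does not depend on $\varphi$. As $e$ is primitive, $|S_g|\leq N\beta_{a,b}(\fm)$. Expand the two factors $D_A$, and use \eqref{eq:conj} and \eqref{eq:orth1} to sum over $g$. By \eqref{eq:l1} and \eqref{eq:good1},
\[\langle WD_A\rangle_{a,b}\ll\Delta^{O(1)}N^{5\eta}\beta_{a,b}(\fm)\ll\Delta^{O(1)}N^{-\eta}.\]

For both choices of $\Phi$, the right side of \eqref{eq:cs} is therefore $O(\delta_0\kappa)$. By \eqref{eq:norms}, we also have $|\BE\,\mathbf1_{X_0}P_1|^2\ll\delta_0\kappa$. Now sum \eqref{eq:zero} over $X_0$. Since $V(1/A)=1+o(1)$, we obtain $\delta_0\ll\sqrt{\delta_0\kappa}$. Hence $\delta_0\ll1/\log\log N$.
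\end{proof}

\begin{proof}[Proof of (2)]
Let $1\leq r\leq r_1:=\lceil(2/\eta)\log\log N\rceil$. Let $\rho$ be the measure on $[1,\infty)$ with $\rho([1,y])=(\log y/\log A)^r$. Since $\int y^{-z}d\rho(y)=r!\,(z\log A)^{-r}$, we have
\[V^*(t):=\frac{r!}{(\log A)^r}V_r(t)=\int_1^\infty V(ty)\,d\rho(y).\]
If $L(s,\varphi)$ vanishes to order greater than $r$, the computation which gave \eqref{eq:zero} now gives
\begin{equation}\label{eq:high}
V^*(1/A)+\sum_{\RN\fa>R}\frac{\theta(\fa)\varphi_u(\fa)}{\sqrt{\RN\fa}}V^*\left(\frac{\RN\fa}A\right)+(-1)^rW(\varphi)\int_1^\infty D_{Ay}(\varphi)\,d\rho(y)=0.
\end{equation}
The first term is at least $V(1)$, because $\rho([1,A])=1$.

In the second term, the ideals of norm greater than $N^{1-\eta/2}$ are negligible. For $t\geq R/A$, the exponential decay of $V$ gives
\[V^*(t)\leq\rho([1,A/\sqrt R])+O(1/N)\ll(1-\eta/2)^r.\]
By \eqref{eq:mean} and Lemma \ref{le:sieve}, the second term has norm $O((1-\eta/2)^r)$.

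In the third term, $D_{Ay}\ll\exp(-y^{1/5})$ for $y\geq N^{4\eta}$, so this range is negligible. The remaining range has measure at most $(5\eta)^r$. By Lemma \ref{le:dual}, the third term has norm $O((5\eta)^r\log\log N)$.

Chebyshev's inequality applied to \eqref{eq:high} now shows that
\[\delta_r\ll e^{-\eta r}(\log\log N)^2\qquad(1\leq r\leq r_1).\]
The sequence $\delta_r$ is nonincreasing, and the order of vanishing of each $L(s,\varphi)$ is $O(\log N)$ by \cite{IK}, Proposition 5.7. Put $r_0=\lceil(3/\eta)\log\log\log N\rceil$. By part (1),
\[\BE\,\ord_{s=k}L(s,\varphi)=\sum_{r\geq0}\delta_r\ll r_0\delta_0+\sum_{r=r_0}^{r_1}\delta_r+\delta_{r_1}\log N\ll\frac{\log\log\log N}{\log\log N}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
Constants may now depend on $E$. Let $\psi$ be the Hecke character of $E$ and $\ff$ its conductor, and take $k=1$. By the main theorem of complex multiplication, the Artin symbol of $\alpha\CO$ acts on $E[\fm]$ as multiplication by $\alpha$, for every $\alpha\equiv1\bmod\ff$ prime to $\fm$. So for either choice of $F$, the field $F$ lies in the ray class field modulo $\fm\ff$, and
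\[[F:K]\gg\#G_\fm\gg N\Delta^{-O(1)}.\]
Let $\chi$ run over the characters of $\Gal(F/K)$. The primitive characters attached to the $\psi\chi$ are distinct elements of $\bigcup_{\fn\mid\fm\ff}X(\fn)$, and this union has $O([F:K])$ elements. By Deuring's theorem, $L(s,E/F)=\prod_\chi L(s,\psi\chi)L(s,\ov{\psi\chi})$. Hence
\[\ord_{s=1}L(s,E/F)\leq2\sum_{\fn\mid\fm\ff}\ \sum_{\varphi\in X(\fn)}\ord_{s=1}L(s,\varphi).\]
The ideals $\fn$ of norm at most $\sqrt N$ account for $O(\Delta^{O(1)}\sqrt N)$ characters, each with order of vanishing $O(\log N)$. For the other $\fn$ we apply Theorem \ref{th:2} (2). This proves the first assertion.

In the same way, Theorem \ref{th:2} (1) shows that $L(1,\psi\chi)L(1,\psi\chi^{-1})\neq0$ for all but $O([F:K]/\log\log N)$ characters $\chi$. By Rubin's extension \cite{Ru} of the Coates-Wiles theorem, a character with this property does not occur in $E(F)\otimes_\BZ\BC$.
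\end{proof}

\end{document}
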